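\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}\newcommand{\LL}{\mathbb L}\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}\newcommand{\n}{\mathfrak n}
\newcommand{\cE}{\mathcal E}\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\sS}{\mathsf S}\newcommand{\bU}{\mathbf U}
\newcommand{\Ohat}{\widehat{\mathscr O}}\newcommand{\Nbar}{\overline N}
\newcommand{\Qpbar}{\overline{\Q}_p}\newcommand{\ps}{\mathrm{ps}}
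\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Endomorphisms of completed cohomology]{Endomorphisms of completed cohomology\\ and of patched modules for $\GL_n(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any finite extension of $\Q_p$ and let $n\ge2$. We prove that the ring of all $\PGL_n(F)$-equivariant endomorphisms of the non-Eisenstein completed cohomology of a definite unitary group is finite over the big Hecke algebra, and that a local Galois pseudodeformation ring maps to its centre. No compatibility with Hecke operators is assumed. We also prove that the commutant of $R_\infty$ and $\GL_n(\OO_F)$ on the patched module $M_\infty$ is a finite commutative $R_\infty$-algebra.
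\end{abstract}

\maketitle

\section{Introduction}

Our aim is to show, in every rank and over every $p$-adic field, that the representation of the $p$-adic group on a space of $p$-adic automorphic forms has no endomorphisms beyond those supplied by Galois deformation theory, up to a finite extension.

\subsection{Background}
Let $F/\Q_p$ be finite. When $p\nmid 2n$, Caraiani, Emerton, Gee, Geraghty, Pa\v{s}k\=unas and Shin \cite{CEGGPS1} attach to $\bar r:G_F\to\GL_n(\F)$ a module $M_\infty$ with commuting actions of $\GL_n(F)$ and of an algebra $R_\infty$ over the framed deformation ring of $\bar r$. It is a candidate for the $p$-adic local Langlands correspondence. In \cite{CEGGPS2} they show that for $\GL_2(\Q_p)$ and most $\bar r$, the module $M_\infty$ is a base change of a projective envelope $\widetilde P$, and that the deformation ring $R_p$ is the full ring of $\GL_2(\Q_p)$-endomorphisms of $\widetilde P$. So the group representation alone recovers the deformation ring.

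That theorem has two halves. The first is that every endomorphism commutes with $R_p$. Its proof uses that a two-dimensional crystalline representation of $G_{\Q_p}$ is essentially determined by its weights and its Weil--Deligne representation, which is false for the other groups $\GL_n(F)$. The second half is that the commutant of $R_p$ is no larger than $R_p$. Its proof rests on \cite{Pas}, and hence on Colmez's functor, and \cite[\S6]{CEGGPS2} asks for an argument that avoids this functor.

For other groups, Scholze \cite{Sch18} (for $n=2$) and K.~Liu \cite{Liu} recover the local Galois representation, under suitable hypotheses, from completed cohomology together with its Hecke action. We know of no earlier bound on the size of the endomorphism ring.

\subsection{The present paper}\label{setting}
Fix a prime $p$ and $n\ge 2$. Let $L$ be a CM field which contains an imaginary quadratic field $L_0$ in which $p$ splits, and which is unramified over its maximal real subfield $L^+$ at all finite places. Let $\bU/L^+$ be a unitary group in $n$ variables for $L/L^+$ that is compact at infinity and quasi-split at all finite places. Choose a place $v\mid p$ of $L^+$ and a place of $L$ above it. Put $F=L^+_v$, so that $\bU(L_v^+)=\GL_n(F)$. Let $U^v=\prod_{w\ne v}U_w$ be a neat compact open subgroup of $\bU(\mathbb A_{L^+}^{\infty,v})$, hyperspecial at the inert places. Put
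\[
G=\PGL_n(F),\qquad \sS=\bU(L^+)\backslash \bU(\mathbb A_{L^+}^\infty)/F^\times U^v,\qquad A=\mathcal C(\sS,\OO).
\]
Thus $A$, the module of continuous functions, is completed cohomology with trivial central character at $v$.

We use the Hecke operators at almost all places of $L$ lying over primes split in $L_0$. Let $\m$ be a maximal ideal of the big Hecke algebra whose Galois representation is absolutely irreducible, and let $\TT$ be the localisation at $\m$. It is a complete local noetherian ring acting faithfully on the direct summand $A_\m$ of $A$, and it carries a representation $r:G_L\to\GL_n(\TT)$.

\begin{thm}\label{main}
Let $(A_\m,\TT,r)$ and $(A'_{\m'},\TT',r')$ come from two sets of global data with the same $n$ and $F$. There is a finite Galois extension $F'/F$ with the following properties.
\begin{enumerate}
\item Every $\OO[G]$-linear map $A_\m\to A'_{\m'}$ intertwines the coefficients of the characteristic polynomials of $r(\gamma)$ and $r'(\gamma)$, for all $\gamma\in G_{F'}$.
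\item The module $\Hom_{\OO[G]}(A_\m,A'_{\m'})$ vanishes unless the two residual pseudorepresentations of $G_{F'}$ agree. If they agree, it is finitely generated over their pseudodeformation ring $R^\ps$.
\item The ring $\End_{\OO[G]}(A_\m)$ is a finitely generated $\TT$-module. More precisely, it is finite and torsion free over a central subring $\OO[[x_1,\dots,x_b]]\subset\TT$, where $b=[F:\Q_p](n^2+n-2)/2$.
\end{enumerate}
\end{thm}

There is no hypothesis on $p$, on $F$ or on $\bar r|_{G_F}$, and no Taylor--Wiles hypothesis.

\begin{rem}
The set $\sS$ is a finite union of quotients $\Gamma\backslash G$ by cocompact arithmetic lattices. By Frobenius reciprocity, an $\OO[G]$-linear map $\mathcal C(\Gamma\backslash G,\OO)\to\mathcal C(\Gamma'\backslash G,\OO)$ is the same as a $\Gamma'$-invariant $\OO$-valued measure on $\Gamma\backslash G$. So Theorem~\ref{main} is a rigidity theorem for $p$-adic valued measures: after localising at $\m$, the invariant measures form a finite module over the closure of the Hecke correspondences. It may be compared with Ratner's theorem for real valued measures \cite{Rat}, although the proofs are unrelated.
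\end{rem}

For patched modules we prove the second half of the theorem of \cite{CEGGPS2}, up to a finite extension. Only the maximal compact subgroup is needed.

\begin{thm}\label{patched}
Let $M_\infty$ be a patched module for $\GL_n(F)$ as in \cite{CEGGPS1}. Then $\End_{R_\infty[[\GL_n(\OO_F)]]}(M_\infty)$ is commutative, and is finitely generated as an $R_\infty$-module.
\end{thm}

Let us sketch the proofs. Both halves are proved by ``capture'', that is, by the density of some class of classical vectors. The two halves use different classes.

For the finiteness we use algebraic vectors, and make their density quantitative. Let $b$ be the dimension over $\Q_p$ of a Borel subgroup. The action of an operator on the $k$-th infinitesimal quotient of the Iwasawa module modulo $\varpi$ is determined by its action on forms of weight $O(k)$. These span a space of dimension $O(k^b)$. On the other hand, we find $b$ elements of the deformation ring that form a regular sequence on the module. If $h$ operators are linearly independent over these $b$ variables, then they produce at least $chk^b$ independent operators on the same quotient, with $c>0$ independent of $h$. This bounds $h$. The comparison of two growth rates is modelled on the holonomy bounds of Calegari--Dimitrov--Tang \cite{CDT}. Growth in the weight was used to study mod $p$ Hecke algebras by Medvedovsky \cite{Med}.

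The regular sequence comes from a bound on the dimension of the closed fibre. Dospinescu--Pa\v{s}k\=unas--Schraen \cite{DPS1,DPS2} showed that infinitesimal characters vary in families and that they bound dimensions. Sharp bounds for $\GL_2$ are in \cite{BHHMS,Sor}. We follow Sorgdrager \cite{Sor}, who treats a single Banach representation of $\GL_2(F)$ by taking symbols of Casimir elements at many radii. We need his method for families and in any rank. For this we combine it with Laumon's argument that the global nilpotent cone is isotropic \cite{Lau}.

For the centrality we use pluricanonical forms on the quotients of Drinfeld's space by the lattices $\Gamma$. As Scholze observed \cite{Sch18}, a $G$-equivariant map induces a Galois equivariant map on the \'etale cohomology of these quotients. We show that the induced map determines the original one. The reason is that pluricanonical forms, restricted to one $G$-orbit, are dense in the continuous functions on $\Gamma\backslash G$.

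\subsection{What is not proved}
The central problem left open by \cite{CEGGPS1,CEGGPS2} is whether $M_\infty$ is independent of the global choices. We do not solve it. We also do not show that the finite $R_\infty$-algebra of Theorem~\ref{patched} equals $R_\infty$. Finally, we prove centrality for completed cohomology, and not for $M_\infty$.

\subsection{Outline of the paper}
Section~\ref{s:fibre} constructs the regular sequence. Section~\ref{s:count} proves an abstract finiteness theorem, and Section~\ref{s:patched} applies it to patched modules. Section~\ref{s:drinfeld} treats Drinfeld's space. Theorem~\ref{main} is proved in Section~\ref{s:global}.

\subsection{Notation}
We write $d=[F:\Q_p]=ef$, where $e$ is the ramification degree, and $q=p^f$. The coefficient field $E$ is a finite extension of $\Q_p$, with ring of integers $\OO$, uniformiser $\varpi$ and residue field $\F$. We enlarge it whenever convenient; this does not affect our theorems. We fix inclusions $F\subset E\subset C=\mathbb C_p$ and call the first one $\tau$.

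In Sections~\ref{s:fibre} and~\ref{s:count}, $K$ denotes either $\GL_n(\OO_F)$ or $\PGL_n(\OO_F)$, and
\[
\delta=dn(n-1)/2,\qquad b=\dim_{\Q_p}K-\delta .
\]
We write $V_\lambda$ for the irreducible $\Q_p$-algebraic $E$-representation of $K$ of highest weight $\lambda$. If $N$ is an $\OO[[K]]$-module with $m$ generators, we put
\[
\Nbar=N/\varpi N,\qquad N(\lambda)=\Hom_{\OO[[K]]}(N,V_\lambda),
\]
so that $\dim N(\lambda)\le m\dim V_\lambda$.

We fix an open normal uniform subgroup $K'\subset K$, and let $\n$ be the maximal ideal of $\F[[K']]$. The dimension of a finitely generated $\F[[K']]$-module $Q$ is the degree of growth of $\dim_\F Q/\n^kQ$. It does not depend on $K'$, and it equals $\dim K$ minus the grade of $Q$. The ring $\F[[K']]$ is Auslander regular, so a non-zero submodule of a module of projective dimension at most $i$ has grade at most $i$. See \cite{Ven,AB} for these facts.

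\section{Infinitesimal characters and regular sequences}\label{s:fibre}

In this section $N$ is a non-zero finitely generated projective $\OO[[K]]$-module. We let $R$ be a complete local noetherian $\OO$-algebra with residue field $\F$, acting continuously on $N$ by $K$-endomorphisms. Rigid analytic functions on the generic fibre of $\Spf R$ then act on the finite-dimensional spaces $N(\lambda)$. Let $\mathfrak g_\tau\cong\mathfrak{gl}_n(E)$ be the factor of $\mathfrak{gl}_n(F)\otimes_{\Q_p}E$ indexed by $\tau$, and let $\mathfrak z$ be the centre of its enveloping algebra.

\begin{defn}\label{inf}
We say that $R$ \emph{interpolates the infinitesimal character} if for each $z\in\mathfrak z$ there is a rigid analytic function $\chi(z)$ on the generic fibre of $\Spf R$ which acts on every $N(\lambda)$ by the scalar through which $z$ acts on $V_\lambda$.
\end{defn}

\begin{prop}\label{regular}
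If $R$ interpolates the infinitesimal character, then $\dim N/\m_RN\le\delta$, and there are $x_1,\dots,x_b\in\m_R$ which form a regular sequence on $\Nbar$.
\end{prop}

The proof takes the rest of the section.

\subsection{Nilpotent pencils}
Here we work with varieties over $\overline\F_p$. A tuple of $n\times n$ matrices is called \emph{null} if all its linear combinations are nilpotent.

\begin{lem}\label{isotropic}
Let $O_1,O_2,O_3$ be nilpotent conjugacy classes. The variety of null triples $(y_1,y_2,y_3)\in O_1\times O_2\times O_3$ with $y_1+y_2+y_3=0$ has dimension at most $\frac12\sum_i\dim O_i$.
\end{lem}

\begin{proof}
Let $k$ be the function field of an irreducible component, and let $(y_1,y_2,y_3)$ be the generic point. The $\overline\F_p$-derivations of $k$ form a $k$-vector space whose dimension is that of the component. This space embeds in the tangent space $\bigoplus_i[\mathfrak{gl}_n(k),y_i]$. The forms $\omega_i(\alpha,\alpha')=\tr(\alpha[\alpha',y_i])$ induce a non-degenerate alternating form on the tangent space. It suffices to show that any two derivations $\partial,\partial'$ are orthogonal.

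On $\mathbb P^1_k$, with coordinate $T$ killed by $\partial$ and $\partial'$, consider
\[
\Phi=\Bigl(\frac{y_1}{T}+\frac{y_2}{T-1}\Bigr)dT .
\]
It is nilpotent and has residues $y_1,y_2,y_3$ at $0,1,\infty$. The kernels of its powers form a flag of subbundles of the trivial bundle. Let $\mathfrak p$ be the bundle of parabolic subalgebras stabilising this flag, and $\mathfrak u$ its nilradical, so that $\Phi$ takes values in $\mathfrak u$.

Locally on $\mathbb P^1_k$, choose an invertible matrix $g$ of functions carrying a standard flag to this flag. Put $a=(\partial g)g^{-1}$ and $a'=(\partial'g)g^{-1}$. Differentiating $g^{-1}\Phi g$ shows that $\partial\Phi-[a,\Phi]$ and $\partial'\Phi-[a',\Phi]$ take values in $\mathfrak u$. Another choice of $g$ changes $a$ and $a'$ by sections of $\mathfrak p$. Since $\tr(\mathfrak p\mathfrak u)=0$, the differential
\[
\eta=\tr\bigl(a\,\partial'\Phi-a'\,\partial\Phi-a[a',\Phi]\bigr)
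\]
does not depend on $g$. It is therefore globally defined, with at most simple poles at $0,1,\infty$.

We compute its residue at $0$. Any two flags in $k^n$ admit a common adapted basis. So we may assume that $g(0)$ also carries some coordinate flag to the flag $(\ker y_1^j)_j$. Let $\mathfrak q$ be the stabiliser of the latter. Write $y_1=hy^0h^{-1}$, where $y^0$ is defined over $\overline\F_p$ and has that coordinate flag as its flag of kernels. Put $\alpha=(\partial h)h^{-1}$, and define $\alpha'$ similarly. Then $\partial y_1=[\alpha,y_1]$ and $\alpha-a(0)\in\mathfrak q$, and likewise for $\partial'$. Hence
\[
\operatorname{res}_0\eta=\omega_1(\alpha,\alpha')-\omega_1\bigl(\alpha-a(0),\alpha'-a'(0)\bigr)=\omega_1(\alpha,\alpha'),
\]
because $y_1$ lies in the nilradical of $\mathfrak q$. The same computation applies at $1$ and $\infty$. The residues sum to zero, which is the required orthogonality.
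\end{proof}

Let $\Fr$ raise the entries of a matrix to the $q$-th power.

\begin{lem}\label{cycles}
Let $Z$ be the variety of tuples of matrices $(y_0,\dots,y_d)$ such that each pair $(y_j,y_{j+1})$ is null and $y_d=\Fr(y_0)$. Then $\dim Z\le\delta$.
\end{lem}

\begin{proof}
We may fix the conjugacy class $O_j$ of each $y_j$; then $O_d=O_0$. Nilpotent classes have dimension at most $n(n-1)$. By Lemma~\ref{isotropic} and homogeneity, for a given $y_j$ the possible $y_{j+1}$ form a variety of dimension at most
\[
\tfrac12\bigl(\dim O_{j+1}-\dim O_j+n(n-1)\bigr).
\]
Let $Y$ be the variety obtained by dropping the condition $y_d=\Fr(y_0)$. Summing over $j$ gives $\dim Y\le\dim O_0+\delta$.

Consider the conjugation map $\GL_n\times Z\to Y$. Its fibre over $(y_j)_j$ consists of those $g$ for which $\Fr(g)g^{-1}$ conjugates $y_d$ to $\Fr(y_0)$. The Lang map has finite fibres, so this fibre has dimension at most $n^2-\dim O_0$. Thus $n^2+\dim Z\le\dim Y+n^2-\dim O_0$.
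\end{proof}

\subsection{Filtrations}
Analytic functions extend from a closed subspace of an open polydisc. So in proving the bound on $N/\m_RN$ we may assume that $R=\OO[[\xi_1,\dots,\xi_g]]$.

The group $H=1+p^2M_n(\OO_F)$ is uniform, satisfies $[H,H]\subset H^{p^2}$, and has open image in $K$. We view $N$ as a module over $\Lambda=R[[H]]$. Let $\varpi_F$ be a uniformiser of $F$, let $\zeta_1,\dots,\zeta_f$ be a $\Z_p$-basis of $W(\F_q)\subset\OO_F$, and let $\epsilon$ run over the matrix units. Put
\[
u_{j,i,\epsilon}=\exp(p^2\varpi_F^j\zeta_i\epsilon)-1\in\Lambda\qquad(0\le j<e),
\]
and fix an order on these elements.

Choose positive integers $w_0<w_1<\cdots$ such that $w_{l+e}=pw_l$ and such that $w_{l+1}-w_l$ is strictly increasing. To do so, round a large multiple of $p^{l/e}$ for $0\le l<e$. Give $u_{j,i,\epsilon}$ the weight $w_j$.

A \emph{word} is a product of $\varpi^a$, a monomial $\xi^\beta$, and some of the $u$'s. Its \emph{degree} is $(a,|\beta|,w)\in\mathbb N^3$, where $w$ is the total weight of the $u$'s. Each element of $\Lambda$ is uniquely a series of ordered words with Teichm\"uller coefficients. Let $\nu$ be the lexicographically least degree that occurs in this series. For positive rationals $s,t$ with $t<1/(2w_e)$, let $v_{s,t}$ be the least value of $av_p(\varpi)+s|\beta|+tw$ that occurs.

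Both $\nu$ and $v_{s,t}$ define ring filtrations, and in both cases the graded ring is the commutative polynomial ring $\F[\bar\varpi,\bar\xi,\bar u]$. To see this, note that the commutator of two $u$'s is a multiple of $h^{p^2}-1$ for some $h\in H$. So it is a convergent sum of words, each of which is divisible by $p$ or contains at least $p^2$ of the $u$'s. We have $p^2w_0>2w_{e-1}$ and $1>2tw_{e-1}$. Hence reordering a word introduces only words of strictly larger degree, in either sense. The new words are also longer, if $\varpi$ is given length $3$, so repeated reordering converges.

Let $\cD=\cD_{s,t}$ be the completion of $\Lambda[1/p]$ for $v_{s,t}$. Its graded ring is $\F[\bar\varpi^{\pm1},\bar\xi,\bar u]$. It receives continuous maps from the ring of analytic functions on the generic fibre of $\Spf R$ and from the algebra $D(H)$ of locally analytic distributions \cite{ST}.

Write $N=P_0/J$ with $P_0$ finite free over $\Lambda$, and let $\gr J$ be the graded module of $J$ for $\nu$. It is $\bar\varpi$-saturated in $\gr P_0$, since $N$ has no $\varpi$-torsion.

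\begin{lem}\label{grobner}
There is an $s>0$ such that the following holds for all sufficiently small $t$. The submodule $\cD J$ of $\cD\otimes_\Lambda P_0$ is closed, and the $v_{s,t}$-symbol of each of its non-zero elements lies in $(\gr J)[\bar\varpi^{-1}]$.
\end{lem}

\begin{proof}
Choose finitely many $g_i\in J$ whose $\nu$-symbols generate $\gr J$. Every $y\in J$ is then a sum $\sum a_ig_i$ with $\nu(a_ig_i)\ge\nu(y)$. Indeed, such sums form a compact set, so one of them maximises $\nu(y-\sum a_ig_i)$, and a non-zero remainder could be improved.

Applying this twice gives an exact sequence
\[
P_2\xrightarrow{d_2}P_1\xrightarrow{d_1}P_0\to N\to0,
\]
where the $P_i$ are finite free with basis vectors placed in degrees in $\mathbb N^3$. The sequence $\gr P_2\to\gr P_1\to\gr J\to0$ is also exact.

Fix $\gamma_0=(a_0,m_0,k_0)\in\mathbb N^3$. If $tk_0<s$ and $sm_0+tk_0<v_p(\varpi)$, then the linear form defining $v_{s,t}$ is larger on every $\gamma\in\mathbb N^3$ with $\gamma>\gamma_0$ than on $\gamma_0$. So we may choose $s$ such that, for all small $t$, the images of the basis vectors under $d_1$ and $d_2$ have the same symbols for $v_{s,t}$ as for $\nu$. The graded complex of $\cD\otimes P_\bullet$ is then $(\gr P_\bullet)[\bar\varpi^{-1}]$, which is exact in the middle.

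Let $y=d_1y'$ be a non-zero element of $\cD J$. If $v_{s,t}(y')<v_{s,t}(y)$, we can increase $v_{s,t}(y')$ by subtracting an element of the image of $d_2$. The valuation is discrete, so after finitely many steps $v_{s,t}(y')=v_{s,t}(y)$. Both assertions follow.
\end{proof}

\begin{lem}\label{casimir}
Assume that $R$ interpolates the infinitesimal character. With $s,t$ as in Lemma~\ref{grobner}, we have $(z-\chi(z))P_0\subset\cD J$ for all $z\in\mathfrak z$.
\end{lem}

\begin{proof}
Put $N^{\rm an}=D(K)\otimes_{\OO[[K]]}N=D(H)\otimes_{\OO[[H]]}N$. The module $N$ is free over $\OO[[K']]$, and a power of $\m_R$ acts by matrices with entries in the maximal ideal of $\OO[[K']]$. Such entries have norm less than $1$, uniformly, for each of the norms defining $D(K')$. So the series $\chi(z)$ converges to an endomorphism of $N^{\rm an}$.

By Amice's theorem, algebraic functions are dense in the locally analytic functions on $K$. So $D(K)\to\prod_\lambda\End V_\lambda$ is injective. As $N$ is projective, the maps $N^{\rm an}\to V_\lambda$ given by the elements of the spaces $N(\lambda)$ are jointly injective. Hence $z=\chi(z)$ on $N^{\rm an}$. Now apply the natural map $N^{\rm an}\to\cD\otimes_\Lambda N$. It is continuous and $R$-linear, and its target is Hausdorff by Lemma~\ref{grobner}.
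\end{proof}

\begin{proof}[Proof of Proposition~\ref{regular}]
We first compute the symbols of the matrix units $\epsilon_\tau\in\mathfrak g_\tau$. Let $(\zeta_i^*)$ be the basis dual to $(\zeta_i)$ under the trace. Let $\Psi$ be the Eisenstein polynomial of $\varpi_F$ over $W(\F_q)$, and write $\Psi(T)/(T-\varpi_F)=\sum c_jT^j$. Then $v_p(c_j)=(e-1-j)/e$, and $(c_j\zeta_i^*/\Psi'(\varpi_F))$ is the $\Q_p$-basis of $F$ dual to $(\varpi_F^j\zeta_i)$. So, up to a fixed non-zero scalar,
\[
\epsilon_\tau=\sum_{j,i}\tau(c_j\zeta_i^*)\log(1+u_{j,i,\epsilon}).
\]
Among the terms $u^m/m$ of a logarithm with $v_p(m)=k$, the term with $m=p^k$ has strictly least valuation. Putting $l=j+ek$, the valuation of its contribution to $\epsilon_\tau$ is $tw_l-l/e$ plus a constant.

Now fix a large $l$ and take $t=1/\bigl(e(w_{l+1}-w_l)\bigr)$. By strict convexity of $(w_l)$, the minimum is attained at exactly the two indices $l$ and $l+1$. As $l\to\infty$ we have $t\to0$, and the minimum tends to $-\infty$ because $tw_l$ stays bounded. Define matrices
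\[
Y_{j+ek}=\Bigl(\sum_i\overline{\zeta_i^*}\,\bar u_{j,i,\epsilon}^{\,p^k}\Bigr)_\epsilon\in M_n(\F[\bar u]).
\]
The matrix of symbols of the $\epsilon_\tau$ is then
\[
c\,\bar\varpi^aY_l+c'\bar\varpi^{a'}Y_{l+1},\qquad c,c'\in\F^\times,\quad a\ne a'.
\]

Let $\Theta$ be a non-leading coefficient of the characteristic polynomial, and let $z\in\mathfrak z$ be its symmetrisation. Then $z$ is $\Theta((\epsilon_\tau)_\epsilon)$, with the factors in any order, plus terms of lower degree. The entries of $Y_l$ are algebraically independent, so $\Theta(c\bar\varpi^aY_l+c'\bar\varpi^{a'}Y_{l+1})$ is non-zero. The valuation of $\chi(z)$ does not depend on $t$. So for large $l$ this polynomial is the symbol of $z-\chi(z)$.

By Lemmas~\ref{grobner} and~\ref{casimir}, it multiplies $\gr P_0$ into $(\gr J)[\bar\varpi^{-1}]$. The module $\gr J$ is $\mathbb N^3$-graded and $\bar\varpi$-saturated. Hence each coefficient of the polynomial $\Theta(Y_l+TY_{l+1})$ in $T$ multiplies $\gr P_0$ into $\gr J$. These coefficients involve neither $\bar\varpi$ nor $\bar\xi$. Reducing modulo $\m_R$, we see that they kill the graded module of $Q=N/\m_RN$ for the weight filtration of $\F[[H]]$.

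Thus $(Y_l,Y_{l+1})$ is null at each point of the support of $\gr Q$, for all large $l$. We have $Y_{l+d}=\Fr(Y_l)$. The map $(Y_l,\dots,Y_{l+d})$ is injective on points, because the matrix $\bigl((\overline{\zeta_i^*})^{1/p^k}\bigr)_{i,k}$ is invertible when $k$ runs over $f$ consecutive integers. By Lemma~\ref{cycles} the support has dimension at most $\delta$. The weight filtration is linearly comparable with the filtration by powers of the maximal ideal, so $\dim Q\le\delta$.

Finally, suppose that $i<b$ and that $x_1,\dots,x_i\in\m_R$ is a regular sequence on $\Nbar$. The module $N_i=\Nbar/(x_1,\dots,x_i)\Nbar$ has projective dimension at most $i$ over $\F[[K']]$. So all its non-zero submodules have dimension at least $\dim K-i>\delta$. By the Artin--Rees lemma for the central ideal $\m_R$ of the noetherian ring $R[[K']]$, the submodule $N_i[\m_R]$ embeds in some $N_i/\m_R^aN_i$. The latter has dimension at most $\delta$, so $N_i[\m_R]=0$. As a noetherian $R[[K']]$-module, $N_i$ has only finitely many associated primes in $R$, and none of them is $\m_R$. Prime avoidance gives $x_{i+1}$.
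\end{proof}

\section{Capture with estimates}\label{s:count}

In this section $N$ is a finitely generated projective $\OO[[K]]$-module with a continuous commuting action of $R_0=\OO[[x_1,\dots,x_b]]$. We assume that $x_1,\dots,x_b$ is a regular sequence on $\Nbar$. We write $\overline R_0=R_0/\varpi$, with maximal ideal $\mathfrak x$.

\begin{lem}\label{weights}
There is a constant $c_1$, depending only on $K$ and $K'$, with the following property. For each $k\ge1$ there is a finite set $\Sigma_k$ of weights with $\sum_{\lambda\in\Sigma_k}\dim V_\lambda\le c_1k^b$, such that every $K$-endomorphism of $N$ which kills $N(\lambda)$ for all $\lambda\in\Sigma_k$ also kills $\Nbar/\n^k\Nbar$.
\end{lem}

\begin{proof}
Embed $K$ in a matrix ring over $\OO_F$ by the standard or the adjoint representation, and identify that ring with $\Z_p^m$. Let $p^j$ be the least power of $p$ with $p^j\ge k$. An $\F$-valued function on $K/(K')^{p^j}$ extends to a function on $(\Z/p^{j+j_0})^m$, where $j_0$ does not depend on $k$. By Mahler's expansion and Lucas' theorem, it is the reduction of an $\OO$-valued polynomial function on $\Z_p^m$ of degree $O(k)$.

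On $K$, such polynomials are sums of matrix coefficients of the $V_\lambda$ with $|\lambda|=O(k)$. Let $\Sigma_k$ be this set of weights. It has $O(k^{b-\delta})$ elements, and each has $\dim V_\lambda=O(k^\delta)$ by Weyl's formula.

Let $I$ be the kernel of $\OO[[K]]\to\prod_{\lambda\in\Sigma_k}\End V_\lambda$. By the above, $I$ maps to zero in $\F[K/(K')^{p^j}]$, and hence in $\F[[K]]/\n^k\F[[K]]$. Since $N$ is projective, an endomorphism which kills the spaces $N(\lambda)$ for $\lambda\in\Sigma_k$ has image in $IN$.
\end{proof}

\begin{lem}\label{modulus}
There are an integer $c_2\ge1$ and a jointly injective family of $\overline R_0$-linear maps $\ell:\Nbar\to\overline R_0$ with the following property. For each $\ell$ in the family there is an $a$ such that $\ell(\n^{c_2k+a}\Nbar)\subset\mathfrak x^k$ for all $k$.
\end{lem}

\begin{proof}
Put $Q=\Nbar/\mathfrak x\Nbar$. Choose a continuous $\F$-linear section $\sigma:Q\to\Nbar$ with $\sigma(\n^kQ)\subset\n^k\Nbar$ for all $k$. As $x_1,\dots,x_b$ is regular, each $y\in\Nbar$ has a unique expansion $y=\sum_\alpha x^\alpha\sigma(y_\alpha)$ with $y_\alpha\in Q$.

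The graded ring of $\F[[K']]$ is noetherian, so the Artin--Rees lemma applies to the submodule $\mathfrak x\Nbar$. It gives a $c_2$ such that
\[
\n^k\Nbar\cap\mathfrak x\Nbar\subset\sum_ix_i\,\n^{k-c_2}\Nbar\quad\text{for all }k,
\]
where $\n^j$ is the unit ideal for $j\le0$. So if $y\in\n^k\Nbar$, then $y=\sigma(y_0)+\sum x_iy^{(i)}$ with $y_0\in\n^kQ$ and $y^{(i)}\in\n^{k-c_2}\Nbar$. Iterating, we find $y_\alpha\in\n^{k-c_2|\alpha|}Q$.

Now let $\ell_0$ run over the linear forms on $Q$ which kill some $\n^aQ$, and put $\ell(y)=\sum_\alpha\ell_0(y_\alpha)x^\alpha$.
\end{proof}

It is essential that $c_2$ does not depend on $\ell$.

\begin{thm}\label{finite}
Let $\cE$ be an $R_0$-submodule of $\End_{R_0[[K]]}(N)$. Suppose there is a constant $\kappa$ such that, for every $\lambda$, the image of $\cE$ in $\End_EN(\lambda)$ spans a space of dimension at most $\kappa\dim V_\lambda$. Then $\cE$ is finitely generated over $R_0$, of rank at most $b!\,c_1c_2^b\kappa$.
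\end{thm}

\begin{proof}
We may replace $\cE$ by its $\varpi$-saturation in $\End_{R_0[[K]]}(N)$. Then $\overline\cE=\cE/\varpi\cE$ acts faithfully on $\Nbar$.

The image of $\cE$ in $\prod_{\lambda\in\Sigma_k}\End N(\lambda)$ preserves a lattice. So it is a free $\OO$-module of rank at most $\kappa c_1k^b$. By Lemma~\ref{weights}, the image of $\overline\cE$ in $\End(\Nbar/\n^k\Nbar)$ has $\F$-dimension at most $\kappa c_1k^b$.

Let $\phi_1,\dots,\phi_h\in\overline\cE$ be linearly independent over $\overline R_0$. The linear forms $\phi\mapsto\ell(\phi y)$, with $y\in\Nbar$ and $\ell$ as in Lemma~\ref{modulus}, are jointly injective on $\overline\cE$. So there are $y_j$ and $\ell_j$ such that
\[
\Delta=\det\bigl(\ell_j(\phi_iy_j)\bigr)_{1\le i,j\le h}\neq0 .
\]
Let $o$ be the $\mathfrak x$-adic order of $\Delta$, and let $a$ be a constant that works for all the $\ell_j$.

Suppose that $\sum t_i\phi_i$ kills $\Nbar/\n^{c_2k+a}\Nbar$, where $t_i\in\overline R_0$. Then $\sum_it_i\ell_j(\phi_iy_j)\in\mathfrak x^k$ for each $j$. By Cramer's rule $\Delta t_i\in\mathfrak x^k$, and so $t_i\in\mathfrak x^{k-o}$. Therefore
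\[
h\cdot\dim_\F\overline R_0/\mathfrak x^{k-o}\le\kappa c_1(c_2k+a)^b .
\]
Dividing by $k^b$ and letting $k\to\infty$ gives $h\le b!\,c_1c_2^b\kappa$.

So $\overline\cE$ has finite rank, and finitely many of the above linear forms embed it in a finite free $\overline R_0$-module. It is therefore finitely generated. As $\cE$ is $\varpi$-adically separated and $\varpi$-torsion free, it is finitely generated over $R_0$, of the same rank.
\end{proof}

\section{Endomorphism rings of patched modules}\label{s:patched}

Here $K=\GL_n(\OO_F)$. We use the following properties of $M_\infty$, proved in \cite[Prop.~2.10, Lem.~4.17, Lem.~4.18]{CEGGPS1}.
\begin{enumerate}
\item[(P1)] There are a power series ring $S$ over $\OO$ and a local map $S\to R_\infty$ such that $M_\infty$ is finitely generated and projective over $S[[K]]$.
\item[(P2)] Let $\sigma^\circ$ be a $K$-stable lattice in $\sigma=V_\lambda^*$. The framed deformation ring acts on $M_\infty(\sigma^\circ)$ through its reduced crystalline quotient of Hodge type $\sigma$. The $R_\infty[1/p]$-module $M_\infty(\sigma^\circ)[1/p]$ is locally free of rank one over its support.
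\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{patched}]
For a local homomorphism $y:S\to\OO$, put $N_y=M_\infty\otimes_{S,y}\OO$. This is a finitely generated projective $\OO[[K]]$-module, and its reduction $\Nbar$ does not depend on $y$. The dual of $N_y(\lambda)$ is $M_\infty(\sigma^\circ)\otimes_{S,y}E$.

The coefficients of the $\tau$-Sen polynomial of the universal lifting are rigid analytic functions \cite{Sen}. On each crystalline locus they are constant, and are given by the Hodge--Tate weights. By (P2) and the Harish-Chandra isomorphism, $R_\infty$ therefore interpolates the infinitesimal character on $N_y$. Proposition~\ref{regular} gives a sequence $x_1,\dots,x_b$ in $R_\infty$ which is regular on $\Nbar$.

By (P2), the finite-dimensional module $N_y(\lambda)^*$ is cyclic over $R_\infty[1/p]$. So the commutant of $R_\infty$ on $N_y(\lambda)$ is commutative, and its dimension is $\dim N_y(\lambda)$. This is at most $m\dim V_\lambda$, with $m$ independent of $y$. By Theorem~\ref{finite}, the rank of $\End_{R_\infty[[K]]}(N_y)$ over $\OO[[x_1,\dots,x_b]]$ is at most a constant $h_0$ independent of $y$.

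Put $S_1=S[[x_1,\dots,x_b]]$ and $\cE=\End_{R_\infty[[K]]}(M_\infty)$. A regular system of parameters of $S_1$ is a regular sequence on the compact module $M_\infty$. Hence $M_\infty$ is a product of copies of $S_1$, and the forms $\phi\mapsto\ell(\phi m)$, with $m\in M_\infty$ and $\ell$ a coordinate, are jointly injective on $\cE$.

Let $\phi_1,\dots,\phi_h\in\cE$ be linearly independent over $S_1$. Some determinant $\det(\ell_j(\phi_im_j))\in S_1$ is non-zero. It stays non-zero after specialising at a suitable $y$, so $h\le h_0$. Thus $\cE$ embeds in a finite free $S_1$-module, and so it is finitely generated.

A commutator in $\cE$ kills every $N_y(\lambda)$. By the density of algebraic functions it kills every $N_y$, and by (P1) it is then zero.
\end{proof}

\begin{cor}
In the setting of \cite{CEGGPS2}, the ring $\End_{\GL_2(\Q_p)}(\widetilde P)$ is finite over $R_p$, by an argument that does not use Colmez's functor.
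\end{cor}

\begin{proof}
It is shown in \cite[\S4, \S6]{CEGGPS2}, without that functor, that $R_p$ is central in this ring and that $M_\infty\cong\widetilde P\widehat\otimes_{R_p}R_\infty$, where $R_\infty$ is a power series ring over $R_p$. Setting the variables to zero therefore maps $\End_{R_\infty[\GL_2(\Q_p)]}(M_\infty)$ onto the ring in question.
\end{proof}

\section{Capture by pluricanonical forms}\label{s:drinfeld}

We return to the setting of \ref{setting}. By neatness, $\sS$ is a finite union of sets $\Gamma\backslash G$ with $\Gamma$ discrete, cocompact and torsion free. Let $\cH$ be Drinfeld's space of dimension $n-1$ over $F$, and put
\[
X=(\sS\times\cH)/G=\coprod\Gamma\backslash\cH .
\]
This is a smooth projective variety over $F$, and its canonical bundle $\omega$ is ample \cite{Mus}. Primed symbols refer to a second set of global data.

\subsection{Local systems}\label{locsys}
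Let $D$ be the central division algebra over $F$ of invariant $1/n$. Drinfeld's tower gives a $G$-equivariant pro-\'etale torsor over $\cH$ under the compact group $D^\times/F^\times$. The embedding $\tau$ maps this group to $\PGL_n(E)$.

Let $W$ be the standard representation of $\GL_n(E)$ or its dual, chosen so that the proper step of the associated Hodge filtration is a line. For $k\ge1$, a stable lattice in $\operatorname{Sym}^{nk}W\otimes(\det W)^{-k}$ defines an equivariant $\OO$-local system $\LL_k$ on $\cH$, and hence a local system on $X$. It is de Rham. Let $\mathcal V_k$ be the associated filtered bundle with connection, for our embedding $E\subset C$. By the Kodaira--Spencer isomorphism, the last step of its filtration is $\omega^k$.

We recall two results from \cite[\S\S5--8]{Sch13}. Let $Y$ be $X$ or an open subspace of $\cH$. Let $\Ohat$ be the completed structure sheaf on the pro-\'etale site of $Y_C$, and let $\mu$ be the projection to the \'etale site. First, the Poincar\'e lemma gives an isomorphism
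\[
R\mu_*(\LL_k\otimes_\OO\Ohat)\cong\bigoplus_j\gr^j(\mathcal V_k\otimes\Omega_Y^\bullet)_C(-j),
\]
compatible with \'etale pullback. The summand with the largest $j$ is $\omega^{k+1}$, placed in degree $n-1$. Projecting to it, and trivialising the Tate twist, we get a surjection
\[
\mathrm{HT}:H^{n-1}(Y_C,\LL_k\otimes_\OO\Ohat)\longrightarrow H^0(Y_C,\omega^{k+1}).
\]
Second, for $Y=X$ the primitive comparison theorem identifies the source with $H^{n-1}(X_C,\LL_k)\otimes_\OO C$.

\subsection{Functoriality}\label{functor}
The following is a form of Scholze's construction \cite[\S6]{Sch18}. Consider the map of v-stacks $\pi:X\to[\cH/G]$. Its pullback to $\cH$ is the projection $\sS\times\cH\to\cH$, and $\sS$ is profinite. So $R\pi_*(\OO/\varpi^m)$ is the sheaf attached to the smooth $G$-representation $A/\varpi^m$, placed in degree zero. Hence
\[
H^{n-1}(X_C,\LL_k)=\varprojlim_mH^{n-1}\bigl([\cH_C/G],\,A/\varpi^m\otimes_\OO\LL_k\bigr).
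\]
It follows that any $\OO[G]$-linear map $\phi:A\to A'$ induces a $G_F$-equivariant map
\[
\phi_*:H^{n-1}(X_C,\LL_k)\to H^{n-1}(X'_C,\LL_k).
\]
This construction is $\OO$-linear and respects composition. It sends Hecke operators to Hecke operators, since these come from finite coverings of $G$-sets.

\begin{prop}\label{faithful}
If $\phi_*$ has torsion image for all sufficiently large $k$, then $\phi=0$.
\end{prop}

\begin{proof}
Choose a point $z\in\cH(C)$ whose affine coordinates are algebraically independent over $F$. Its stabiliser in $G$ is trivial. Let $Y\subset\cH$ be a small affinoid containing $z$, and trivialise $\omega$ on $Y$. Each $s\in\sS$ gives an \'etale map $i_s:Y\to X$. For $\eta\in H^0(X_C,\omega^k)$ put
\[
[\eta](s)=(i_s^*\eta)(z).
\]
This defines an element $[\eta]$ of $\mathcal C(\sS,C)=A\widehat\otimes_\OO C$. We claim that for $c\in H^{n-1}(X_C,\LL_k)$,
\begin{equation}\label{compat}
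[\mathrm{HT}(\phi_*c)]=(\phi\widehat\otimes1)\,[\mathrm{HT}(c)].\tag{$*$}
\end{equation}

To prove this, take an affinoid perfectoid profinite Galois cover of $Y_C$ that trivialises $\LL_k$. The continuous cochain complex $B^\bullet$ of this cover computes the cohomology of $\LL_k\otimes\Ohat$ on $Y_C$. It is a complex of Banach modules over the affinoid algebra of $Y_C$, and its cohomology is finitely generated by \ref{locsys}. So the coboundaries are closed, by the open mapping theorem. Hence the linear form $\theta(\beta)=\mathrm{HT}(\beta)(z)$ on cocycles $\beta$ of degree $n-1$ is continuous.

On affinoid perfectoid spaces over $\cH_C$, the sheaf $R\pi_*\Ohat$ is $A\widehat\otimes\Ohat$. The map $\phi$ acts on it compatibly with its action on $\pi_*\OO$. So the cohomology of $\LL_k\otimes\Ohat$ on $\sS\times Y_C$ is computed by $A\widehat\otimes B^\bullet=\mathcal C(\sS,B^\bullet)$. If the pullback of $c$ is represented by a continuous family of cocycles $\beta=(\beta_s)_s$, then the pullback of $\phi_*c$ is represented by $(\phi\widehat\otimes1)\beta$. We have $[\mathrm{HT}(c)](s)=\theta(\beta_s)$. Applying $1\widehat\otimes\theta$ gives \eqref{compat}.

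Now $\mathrm{HT}$ is surjective. So the hypothesis and \eqref{compat} show that $\phi\widehat\otimes1$ kills the span $\mathcal I$ of the functions $[\eta]$, for $\eta\in H^0(X_C,\omega^k)$ and all large $k$. This span is closed under multiplication. The map $s\mapsto i_s(z)$ is injective and $\omega$ is ample. So $\mathcal I$ separates the points of $\sS$ and has no common zero.

By Kaplansky's Stone--Weierstrass theorem \cite{Kap}, $C+\mathcal I$ is dense in $\mathcal C(\sS,C)$. The closure of $\mathcal I$ is then an ideal with no common zero on a profinite set, so it is the unit ideal. Thus $\phi=0$.
\end{proof}

\section{Endomorphism rings of completed cohomology}\label{s:global}

From now on $K=\PGL_n(\OO_F)$ and $N=\Hom_\OO(A_\m,\OO)$. The group $K$ acts freely on $\sS$ with finitely many orbits. So $N$ is a finitely generated projective $\OO[[K]]$-module. For a homomorphism $x:\TT\to\Qpbar$ we write $r_x$ for the specialisation of $r$.

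\subsection{Global input}\label{input}
We use two standard facts about classical automorphic forms.

\smallskip
(G1) \emph{The ring $\TT$ acts semisimply on $N(\lambda)\otimes_E\Qpbar$, and the dimensions of the eigenspaces are bounded independently of $\lambda$. For each eigensystem $x$, the representation $r_x|_{G_F}$ is crystalline, with the Hodge--Tate weights attached to $\lambda$.}

\smallskip
Indeed, $N(\lambda)$ is a space of algebraic automorphic forms of fixed level, spherical at $v$. Since $\bar r$ is absolutely irreducible, the automorphic representations that contribute have cuspidal base change. By \cite[Cor.~5.3, Thms.~5.4 and~5.9]{Lab} and our choice of level at the inert places, each eigensystem comes from a single automorphic representation, which has multiplicity one. Its space of invariants has bounded dimension, by Bernstein's uniform admissibility theorem \cite{Ber}. The last assertion is local-global compatibility at $p$ \cite{Car}.

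\smallskip
(G2) \emph{Put $H_k=H^{n-1}(X_C,\LL_k)_\m\otimes_\OO\Qpbar$. There is a finite Galois extension $F'/F$, independent of $k$, such that the following hold. The ring $\TT$ acts semisimply on $H_k$. If $H_k[x]\neq0$, then every irreducible constituent of $H_k[x]|_{G_{F'}}$ is a constituent of $r_x^\natural|_{G_{F'}}$. Moreover $r_x|_{G_F}$ is semistable, its Frobenius slopes and its Hodge--Tate weights at embeddings other than $\tau$ are bounded independently of $k$ and $x$, and its weights at $\tau$ are $\pm k(n-1,-1,\dots,-1)+O(1)$.}

\smallskip
Here $r_x^\natural$ is a fixed Tate twist of $r_x$ or of its dual, depending only on normalisations. The action of $\TT$ is the one given by \ref{functor}. It is continuous, because the integral cohomology is finite over $\OO$.

To obtain (G2), take the inner form of the unitary similitude group that has $D^\times$ at $v$, has signature $(1,n-1)$ at one real place, and is unchanged elsewhere. Apply the uniformisation theorem \cite[Thm.~6.50, Cor.~6.51]{RZ}; compare \cite{Liu}. After a finite unramified extension of $F$, it gives a Hecke equivariant finite \'etale cover of $X$ by a union of components of the corresponding Shimura variety. The pullback of $\LL_k$ to this cover is the automorphic local system of the same weight.

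The cohomology of this Shimura variety is computed in \cite[Thm.~1]{Kot} and \cite[\S\S VI.2, VII.1]{HT}. It is a semisimple Hecke module. The constituents of its $x$-part are twists of $r_x^\natural$ by characters coming from the similitude factor. The coefficient system has trivial central character, so these characters have finite order and bounded conductor. They become trivial on $G_{F'}$ for a suitable $F'$. Finally, the cuspidal representation of $\GL_n$ attached to $x$ has the weight of $\LL_k$, and at $v$ it is a finite order unramified twist of the Steinberg representation. The assertions on $r_x|_{G_F}$ follow from \cite{Car}.

\begin{lem}\label{irred}
If $k$ is large and $H_k[x]\ne0$, then $r_x|_{G_F}$ is irreducible.
\end{lem}

\begin{proof}
Suppose there is a subrepresentation of dimension $i$, with $0<i<n$. Its Hodge and Newton numbers are equal. By (G2) its Newton number is bounded independently of $k$. But the sum of its Hodge--Tate weights is $\pm k(n-i)+O(1)$ or $\mp ki+O(1)$. This is impossible for large $k$.
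\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $F'$ as in (G2) for both sets of data.

(1) Let $\phi:A_\m\to A'_{\m'}$ be $\OO[G]$-linear, and extend it by zero to $A$. Let $\gamma\in G_{F'}$, and let $t\in\TT$ and $t'\in\TT'$ be corresponding coefficients of the characteristic polynomials of $r(\gamma)$ and $r'(\gamma)$.

Let $k$ be large, and suppose that the component $H_k[x]\to H'_k[x']$ of $\phi_*$ is non-zero. It is Galois equivariant. So by (G2), $r_x|_{G_{F'}}$ and $r'_{x'}|_{G_{F'}}$ have a common constituent. By Lemma~\ref{irred}, both are restrictions of irreducible $n$-dimensional representations of $G_F$ to a normal subgroup. By Clifford's theorem they are isomorphic, and so $x(t)=x'(t')$.

The Hecke actions are semisimple, so $(\phi t-t'\phi)_*$ vanishes after inverting $p$. This holds for all large $k$. Proposition~\ref{faithful} gives $\phi t=t'\phi$.

(2) Suppose first that some $t$ and $t'$ as above have different residues. Choose $a\in\OO$ such that $t-a\in\m$ and $t'-a$ is a unit. For $y\in A_\m$ we have
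\[
\phi(y)=(t'-a)^{-m}\phi\bigl((t-a)^my\bigr).
\]
The right side tends to zero as $m\to\infty$, so $\phi=0$.

Otherwise the pseudodeformation ring $R^\ps$ maps to both $\TT$ and $\TT'$. It is noetherian, and it is topologically generated by coefficients of characteristic polynomials \cite{Che}. By (1), every $\phi$ is $R^\ps$-linear.

Put $N''=N\oplus N'$. The coefficients of the Sen polynomial, at an embedding of $F'$ extending $\tau$, are rigid analytic functions on the generic fibre of $\Spf R^\ps$ \cite{PQ}. By (G1) and the Harish-Chandra isomorphism, $R^\ps$ interpolates the infinitesimal character on $N''$. Proposition~\ref{regular} gives a sequence $x_1,\dots,x_b$ in the maximal ideal of $R^\ps$ which is regular on $N''/\varpi$. Put $R_0=\OO[[x_1,\dots,x_b]]$. We now apply Theorem~\ref{finite} twice.

First take $\cE=\TT\times\TT'$. Its image in $\End N''(\lambda)$ spans a commutative semisimple algebra, whose dimension is at most $\dim N''(\lambda)$. So $\TT\times\TT'$ is finite over $R_0$, say with $m_1$ generators.

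It follows that each eigenspace of $R_0$ on $N''(\lambda)\otimes\Qpbar$ is a sum of at most $m_1$ Hecke eigenspaces. By (G1), its dimension is at most a constant $m_2$ independent of $\lambda$. Since $R_0$ acts semisimply, its commutant on $N''(\lambda)$ has dimension at most $m_2\dim N''(\lambda)$. So Theorem~\ref{finite} applies again, with $\cE=\End_{R_0[[K]]}(N'')$, and this ring is finite over $R_0$.

By (1), transposition embeds $\Hom_{\OO[G]}(A_\m,A'_{\m'})$ in $\End_{R_0[[K]]}(N'')$ as an $R_0$-submodule. So it is finitely generated over $R_0$, and hence over $R^\ps$.

(3) Take the two sets of data to be equal. The sequence $\varpi,x_1,\dots,x_b$ is regular on the compact module $N$, so $N$ is a product of copies of $R_0$. Hence $R_0$ embeds in $\TT$, and $\End_{\OO[G]}(A_\m)$ is torsion free over $R_0$. It is central by (1), and the finiteness was shown in (2). Finally,
\[
b=d(n^2-1)-\delta=d(n^2+n-2)/2.\qedhere
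\]
\end{proof}

\begin{cor}
If there is a non-zero $\OO[G]$-linear map $A_\m\to A'_{\m'}$, then the images of $\Spec\TT$ and $\Spec\TT'$ in $\Spec R^\ps$ have a common irreducible component.
\end{cor}

\begin{proof}
Both rings are finite and torsion free over $R_0$, so both images are closed of dimension $b+1$. The module $\Hom_{\OO[G]}(A_\m,A'_{\m'})$ is non-zero, finite and torsion free over $R_0$. So its support in $\Spec R^\ps$ has dimension $b+1$. This support lies in both images.
\end{proof}

\end{document}
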